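\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\lr}{\mathcal{L}_{\rm ring}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\SL}{\operatorname{SL}}

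\title{Undecidability of fields of complex meromorphic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
On an open Riemann surface, we show that a meromorphic function with no pole on a given closed discrete set is a sum of two values of a Kochen-type operator attached to that set. This is an analogue of Siegel's four squares theorem, in whose proof curves of genus one take the place of central simple algebras. We give two applications. The field of meromorphic functions on $\C$, or on any other open Riemann surface, has an undecidable first-order theory in the language of rings. Hilbert's tenth problem with coefficients in $\Z[z]$ is unsolvable for the field of meromorphic functions on the unit disc, and hence also for its ring of holomorphic functions.
\end{abstract}

\section{Introduction and main results}

In \cite{RR51}, R. Robinson proved that the ring of entire functions has an undecidable first-order theory. The same question for its fraction field, the field of meromorphic functions on $\C$, has remained open. Undecidability is what one expects from J. Robinson's theorem on $\Q$ \cite{JR49} and the analogy between number theory and value distribution. Much is now known about definability in rings of holomorphic functions (see e.g. \cite{BHR80}, \cite{Huu94}), and Pasten \cite{Pas17} proved undecidability for fields of meromorphic functions in positive characteristic. In characteristic zero the obstacle has been to define a valuation. The undecidability results of \cite{Vid03} and \cite{PV17} for meromorphic functions put a valuation or a place into the language.

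Less is known about Hilbert's tenth problem. It has a negative answer for non-archimedean entire functions \cite{LP95}, \cite{GP15}, for rings of exponential polynomials \cite{CGPPV}, and for functions of several complex variables if a predicate for evaluation is allowed \cite{PV17}. We know of no answer in the literature, with coefficients in $\Z[z]$, for all holomorphic or all meromorphic functions on a plane domain. For background on these questions see \cite{Rub95} and \cite{PZ00}.

This article settles the first-order problem for every open Riemann surface, and Hilbert's tenth problem for the disc. Some notation is needed for the statements. An \emph{open} Riemann surface $X$ is a connected non-compact one. We write $\O(X)$ and $\M(X)$ for its holomorphic and meromorphic functions, $\D$ for the open unit disc with coordinate $z$, and $\lr=\{+,-,\cdot,0,1\}$.

\begin{mainthm}[see Theorem \ref{thm:first}]\label{main:first}
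Let $X$ be an open Riemann surface. The first-order $\lr$-theory of the field $\M(X)$ is undecidable, and $\O(X)$ is defined in $\M(X)$ by an $\lr$-formula which does not depend on $X$. In $\M(\C)$ the set $\Z$ is definable without parameters.
\end{mainthm}

\begin{mainthm}[see Theorem \ref{thm:disc}]\label{main:disc}
No algorithm decides whether a polynomial equation with coefficients in $\Z[z]$ has a solution in $\M(\D)$. The same holds for solutions in $\O(\D)$.
\end{mainthm}

For Theorem \ref{main:first} we first define the holomorphic functions, and then produce a definable family of structures that includes all finite graphs. For Theorem \ref{main:disc} we use the equality cases of the Schwarz lemma, in the interior and at the boundary. They allow us to give existential definitions of an automorphic function and of its cocompact arithmetic group. The integers are read off from the matrices of the group. This second argument needs the hyperbolic metric, and Hilbert's tenth problem for $\O(\C)$ and $\M(\C)$ with coefficients in $\Z[z]$ stays open. For $\M(\C)$ we do obtain a negative answer with coefficients in $\Z[z,e^z]$ (Proposition \ref{prop:exp}).

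Both proofs rest on an existential definition of holomorphy rings. Siegel's theorem, that a totally positive algebraic number is a sum of four squares in its field, replaces a condition at all real places by one equation. We do the same for the condition of having no pole on a closed discrete set $Z\subseteq X$, finite or infinite. Let $R_Z$ be the ring of functions in $\M(X)$ with no pole in $Z$.

\begin{mainthm}[see Theorem \ref{thm:siegel}]\label{main:siegel}
Let $X$ be an open Riemann surface. Let $g\in\O(X)$ have only simple zeros, and let $Z$ be its zero set. Then $R_Z$ is the set of sums
\[
\frac{2x}{1-gx^2}+\frac{2y}{1-gy^2}\qquad(x,y\in\M(X),\ gx^2\ne1,\ gy^2\ne1).
\]
\end{mainthm}

The plan of deriving undecidability from a Siegel-type theorem for a holomorphy ring is taken from Mart\'inez-Ranero and Utreras \cite{MU24}, who carried it out for Kummer towers over $\mathbb{F}_q(t)$. Like Anscombe, Dittmann and Fehm \cite{ADF20}, they bound the number of Kochen operators needed to write an element of the ring by means of a local--global principle. The principle they use is the one for central simple algebras, in the form developed by Poonen \cite{Poo09} and Dittmann \cite{Dit18}; see also \cite{BDD23} for quadratic forms over function fields. Here the local fields have trivial Brauer group, so an algebra cannot detect a point of $X$. A curve of genus one can, and over $\M(X)$ such curves satisfy the Hasse principle. This last fact belongs in substance to Kodaira's theory of elliptic fibrations \cite{Kod63}, and a form of it is used by Buzzard and Lu \cite[Section 3]{BL00}. We include a proof of the version we need. The abundance of holomorphic sections has been regarded as an obstacle to proving undecidability (see the introduction of \cite{PV17}). Our observation is that it makes the valuations definable.

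Section 2 contains the local study of the Kochen operator, and Section 3 the Hasse principle and Theorem \ref{main:siegel}. Theorem \ref{main:first} is proved in Section 4. Section 5 sets up the automorphic function and its rigidity properties, Section 6 turns these into diophantine definitions, and Section 7 deduces Theorem \ref{main:disc}.

\section{The Kochen operator}

Until the end of Section 4, $X$ is an open Riemann surface and $K=\M(X)$. For $p\in X$, let $\M_p$ be the field of meromorphic germs at $p$, and $v_p$ the order at $p$. A nonzero germ is a square exactly when its order is even. We use three classical facts (see \cite[\S\S25--26]{For81}).
\begin{itemize}
\item $H^1(X,\O)=0$.
\item Every divisor with closed discrete support is the divisor of a function (Weierstrass). In particular, $K$ is the fraction field of $\O(X)$.
\item Every function from a closed discrete subset of $X$ to $\C$ extends to an element of $\O(X)$ (interpolation).
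\end{itemize}
By the last two, given disjoint closed discrete sets $Z$ and $Z'$, some holomorphic function equals $1$ on $Z$ and vanishes to prescribed orders on $Z'$.

For $g\in K^\times$ put
\[
\gamma_g(x):=\frac{2x}{1-gx^2},\qquad \Delta(g):=\{p\in X: v_p(g)\text{ is odd}\},
\]
and
\[
S_g:=\{u\in K:\exists y\in K\ (1+gu^2=y^2)\},\qquad T_g:=S_g+S_g.
\]
The relation $f\in T_g$ is given by one existential $\lr$-formula in $f$ and $g$.

\begin{lemma}\label{lem:values}
$S_g$ is the set of values of $\gamma_g$ at the elements $x\in K$ with $gx^2\neq 1$.
\end{lemma}
\begin{proof}
We have $1+g\gamma_g(x)^2=\big((1+gx^2)/(1-gx^2)\big)^2$. Conversely, let $1+gu^2=y^2$, with the sign of $y$ chosen so that $y\ne-1$. Then $x=u/(1+y)$ satisfies $1-gx^2=2/(1+y)$, and so $\gamma_g(x)=u$.
\end{proof}

\begin{lemma}\label{lem:local}
Let $p\in\Delta(g)$ and $u\in\M_p$. Then $1+gu^2$ is a square in $\M_p$ if and only if $v_p(gu^2)>0$. Hence $v_p(gf^2)>0$ for every $f\in T_g$.
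\end{lemma}
\begin{proof}
We may assume $u\neq0$, so that $v_p(gu^2)$ is odd. If it is positive, then $1+gu^2$ has order $0$. If it is negative, then $1+gu^2$ has odd order. The last assertion holds because the inequality $v_p(u)>-v_p(g)/2$ defines an additive group.
\end{proof}

\section{Curves of genus one}

To write a given function as a sum of two elements of $S_g$ is to find a point on a curve of genus one over $K$. The obstruction to patching local points turns out to be topological, and the next lemma removes it.

\begin{lemma}\label{lem:H2}
Let $\Lambda$ be a sheaf of abelian groups on $X$ which is locally constant outside a closed discrete set $\Sigma$. Then $H^2(X,\Lambda)=0$.
\end{lemma}
\begin{proof}
A sheaf supported on $\Sigma$ has no higher cohomology. We may therefore replace $\Lambda$ by the extension by zero of its restriction to $X\setminus\Sigma$. Take a locally finite triangulation of $X$ having the points of $\Sigma$ among its vertices. Since $\Lambda$ is constant on each open simplex, it is acyclic on open stars (see \cite[\S8.1]{KS90}). Its cohomology is thus computed by simplicial cochains, where the value on a simplex $\delta$ lies in the group $\Lambda_\delta$ of sections over the open star of $\delta$. If $e$ is an edge of a triangle $\delta$, then $\Lambda_e\to\Lambda_\delta$ is an isomorphism.

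The dual graph, whose nodes are the triangles, is connected, infinite and locally finite. Exhaust it by finite sets $\emptyset=G_0\subseteq G_1\subseteq\cdots$. For each triangle $\delta$ choose an infinite simple path $P_\delta$ which starts at $\delta$ and avoids $G_n$, with $n$ as large as possible. The complement of $G_n$ has finitely many components, so all but finitely many triangles lie in an infinite one. By K\"onig's lemma their paths avoid $G_n$. Hence each triangle lies on only finitely many of the paths.

A $2$-cochain supported on $\delta$ is the coboundary of a $1$-cochain supported on the edges crossed by $P_\delta$: choose the value on the first edge to give the required value on $\delta$, and the value on each later edge to give $0$ on the triangle before it. For an arbitrary $2$-cochain, do this for every $\delta$ and add. The sum is finite on each edge.
\end{proof}

\begin{proposition}\label{prop:hasse}
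Let $C$ be a smooth projective geometrically connected curve of genus one over $K$. If $C(\M_p)\ne\emptyset$ for all $p\in X$, then $C(K)$ is infinite.
\end{proposition}
\begin{proof}
Write the Jacobian $E$ of $C$ as $y^2=4x^3-g_2x-g_3$. After scaling, $g_2,g_3\in\O(X)$. The zero set $\Sigma$ of $g_2^3-27g_3^2$ is closed and discrete. Let $\E$ and $\mathcal{C}$ be the sheaves on $X$ whose sections over a connected open set $U$ are $E(\M(U))$ and $C(\M(U))$. By hypothesis $\mathcal{C}$ has sections near every point, so it is a torsor under $\E$. We show that $H^1(X,\E)=0$.

The Weierstrass function $\sigma(u;a,b)$ with invariants $a,b$ is an entire function of $(u,a,b)\in\C^3$ \cite{Wei82}. With $\wp=-\partial_u^2\log\sigma$, the functions $\sigma^3\wp$, $\sigma^3\wp'$ and $\sigma^3$ are entire as well. When $a^3\ne27b^2$ they are homogeneous coordinates for the usual uniformization of the cubic $y^2=4x^3-ax-b$. Evaluating them at $(h,g_2,g_3)$, for $h\in\O(U)$, gives a point of $E(\M(U))$. This defines a map of sheaves
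\[
\exp:\O\longrightarrow\E,
\]
which is a homomorphism because it is one on each fibre outside $\Sigma$. Let $\Lambda$ be its kernel and $\E^0$ its image.

A meromorphic map from a Riemann surface to $\PP^2$ is holomorphic. So over $X\setminus\Sigma$ the sheaf $\E$ consists of the holomorphic sections of a smooth family of elliptic curves, and the fibrewise uniformization of this family by $(X\setminus\Sigma)\times\C$ is a covering map. Consequently $\E/\E^0$ is supported on $\Sigma$, and outside $\Sigma$ the sheaf $\Lambda$ is the locally constant sheaf of periods. Consider the exact sequences
\[
H^1(X,\O)\to H^1(X,\E^0)\to H^2(X,\Lambda),
\]
\[
H^1(X,\E^0)\to H^1(X,\E)\to H^1(X,\E/\E^0).
\]
The first one and Lemma \ref{lem:H2} give $H^1(X,\E^0)=0$. The second one then gives $H^1(X,\E)=0$.

Thus $C(K)$ is nonempty, and hence in bijection with $E(K)$. The latter is infinite, since the images of the constants under $\exp$ pass through every point of a smooth fibre.
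\end{proof}

Together with Lemma \ref{lem:values}, the following result contains Theorem \ref{main:siegel}.

\begin{thm}\label{thm:siegel}
For every $g\in K^\times$,
\[
T_g=\{f\in K: v_p(gf^2)>0\text{ for all }p\in\Delta(g)\}.
\]
In particular, if every point of $\Delta(g)$ is a simple zero of $g$, then $T_g=R_{\Delta(g)}$.
\end{thm}
\begin{proof}
Lemma \ref{lem:local} gives one inclusion. Let $f$ belong to the right hand side. If $f=0$ or $gf^2=-4$, then $f/2\in S_g$ and we are done. Otherwise, consider the curve $C\subseteq\PP^3_K$ with equations
\[
y_1^2=w^2+gu^2,\qquad y_2^2=w^2+g(fw-u)^2.
\]
The two binary forms on the right vanish at $u/w=\pm\beta$ and at $u/w=f\pm\beta$, where $\beta^2=-1/g$. These four roots are distinct. So $C$ is a smooth intersection of two quadrics, and has genus one.

If $p\in\Delta(g)$, then $C$ has an $\M_p$-point with $(u,w)=(0,1)$, by Lemma \ref{lem:local}. If $p\notin\Delta(g)$, then $g$ is a square in $\M_p$, and there is a point with $(u,w)=(1,0)$. By Proposition \ref{prop:hasse}, $C(K)$ is infinite, so it contains a point with $w=1$. For this point both $u$ and $f-u$ lie in $S_g$.
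\end{proof}

\section{The first-order theory}

We begin by recovering the ring from the field.

\begin{proposition}\label{prop:O}
A function $f\in K$ is holomorphic if and only if
\[
\forall g\ \big((g\ne0\wedge 1\in T_g)\rightarrow f\in T_g\big).
\]
\end{proposition}
\begin{proof}
We use Theorem \ref{thm:siegel}. If $1\in T_g$, then $v_p(g)>0$ for all $p\in\Delta(g)$, so $\O(X)\subseteq T_g$. If $f$ has a pole at $p$, take $g$ with divisor $p$. Then $T_g=R_{\{p\}}$ contains $1$ but not $f$.
\end{proof}

\begin{rmk}
It follows that $\M(X)\equiv\M(Y)$ if and only if $\O(X)\equiv\O(Y)$, for open Riemann surfaces $X$ and $Y$. It also follows that every isomorphism $\M(X)\to\M(Y)$ maps $\O(X)$ onto $\O(Y)$, a fact due to Iss'sa \cite{Iss66}.
\end{rmk}

As in \cite{BHR80}, we can now quantify over points. The irreducible elements of $\O(X)$ are the functions whose divisor is a single point $p$, and two of them represent the same point when they divide each other. If $t$ represents $p$, then $f(p)=h(p)$ is expressed by $t\mid f-h$.

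Let $\Omega$ be the set of $h\in\O(X)$ such that $h(h-1)$ is a unit. For $f\in\O(X)$, write $p\sim_f q$ if some $h\in\Omega$ agrees with $f$ at both $p$ and $q$. Given $a,b,f_1,f_2\in\O(X)$ with $a$ not a unit, let $G(a,b,f_1,f_2)$ be the directed graph whose vertices are the zeros of $a$, with an edge from $p$ to $q$ when
\[
\exists r\ \big(b(r)=0\ \wedge\ r\sim_{f_1}p\ \wedge\ r\sim_{f_2}q\big).
\]
These graphs are interpreted in $K$ by fixed formulas with parameters $a,b,f_1,f_2$.

\begin{lemma}\label{lem:graphs}
Every nonempty finite directed graph, with loops allowed, is isomorphic to some $G(a,b,f_1,f_2)$.
\end{lemma}
\begin{proof}
Label the vertices by $V=\{2,\dots,N\}$. By Montel's theorem, $\Omega$ is equicontinuous for the spherical metric. So there is a nonempty open set $U\subseteq X$ on which no member of $\Omega$ takes two different values from $V$. Also, $\Omega$ contains the constants in $V$. Therefore, if $p,q\in U$ and $f(p),f(q)\in V$, then $p\sim_fq$ is equivalent to $f(p)=f(q)$.

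Choose distinct points of $U$, one for each vertex and one for each edge. Let $a$ vanish exactly at the former and $b$ exactly at the latter. At the point of a vertex, let $f_1$ and $f_2$ both take its label as value. At the point of an edge, let $f_1$ take the label of the source and $f_2$ the label of the target.
\end{proof}

\begin{thm}\label{thm:first}
The $\lr$-theory of $\M(X)$ is undecidable, and $\O(X)$ is defined in $\M(X)$ by a formula independent of $X$. The set $\Z$ is $\lr$-definable in $\M(\C)$.
\end{thm}
\begin{proof}
The formula for $\O(X)$ is that of Proposition \ref{prop:O}. In the language with one binary relation, let $\Theta$ be the set of sentences true in all the graphs $G(a,b,f_1,f_2)$. If the theory of $\M(X)$ were decidable, $\Theta$ would be computable. Now $\Theta$ contains all valid sentences, and by Lemma \ref{lem:graphs} it contains no sentence which fails in a finite structure. Trakhtenbrot's theorem says that no computable set has these two properties (\cite{Tra53}, see also \cite{BGG97}).

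Let $X=\C$. By Picard's theorem the set of constants is $\Omega\cup\{0,1\}$. We finish with R. Robinson's argument \cite{RR51}. Consider the following condition on a constant $n$, with divisibility taken in $\O(\C)$:
\[
\forall t,f\in\O(\C)\ \Big[\big(t\mid f\ \wedge\ \forall c\in\C\ (t-c\mid f\rightarrow t-c-1\mid f)\big)\rightarrow t-n\mid f\Big].
\]
It holds for $n\in\N=\{0,1,2,\dots\}$, by induction. It fails for all other $n$, as one sees by taking $t=z$ and $f$ with zero set $\N$. So $\N$ is definable, and so is $\Z$.
\end{proof}

Since Theorem \ref{thm:siegel} is uniform in $g$, it also has an existential consequence for the plane.

\begin{proposition}\label{prop:exp}
The set $\Z$ is existentially definable in $\M(\C)$ with parameters $z$ and $e^z$. Hence Hilbert's tenth problem for $\M(\C)$ with coefficients in $\Z[z,e^z]$ is unsolvable.
\end{proposition}
\begin{proof}
A function $c$ is constant if and only if $c^5+1$ is a square, since every holomorphic map from $\C$ to a curve of genus two is constant. For constants $a,b$, we have $e^a=b$ if and only if $e^z-b\in(z-a)T_{z-a}$. It remains to use Laczkovich's existential definition of $\Z$ in $(\C,+,\cdot,\exp)$ (see \cite{KMO12}). Namely, $n\in\Q$ if and only if $e^a=e^{na}=1$ for some $a\ne0$; and a rational $n$ is an integer if and only if $e^a=2$ and $e^{na}\in\Q$ for some $a$. The last assertion follows from Matiyasevich's theorem \cite{Mat70}.
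\end{proof}

\section{A right-angled hexagon}

We pass to the upper half-plane $\HH$, with coordinate $\tau$ and hyperbolic distance $d$. From now on $K=\M(\HH)$. A \emph{self-map} is a holomorphic map $\HH\to\HH$. By the Schwarz--Pick lemma, a self-map does not increase $d$, its derivative at a fixed point has modulus at most $1$, and it equals any automorphism with which it agrees at two points.

Put $\rho:=2+\sqrt3$ and $\ell:=\log\rho$, so that $\cosh\ell=2$. Let $\Gamma^*$ be the set of matrices
\begin{equation}\label{eq:matrix}
\begin{pmatrix}x_0+x_1\sqrt3&x_2+x_3\sqrt3\\-x_2+x_3\sqrt3&x_0-x_1\sqrt3\end{pmatrix},
\quad x_j\in\Z,\quad x_0^2-3x_1^2+x_2^2-3x_3^2=1.
\end{equation}
This is the group of elements of norm one in a quaternion order. It is discrete in $\SL_2(\R)$, because $x_0,\dots,x_3$ are linear coordinates on the space of real $2\times2$ matrices.

\begin{lemma}\label{lem:even}
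Every even integer is the coordinate $x_3$ of an element of $\Gamma^*$.
\end{lemma}
\begin{proof}
Let $x_3$ be even and $m=1+3x_3^2$, so that $m\equiv1\pmod{12}$. We must represent $m$ over $\Z$ by $q=x_0^2-3x_1^2+x_2^2$. The form $q$ is isotropic over $\R$ and over $\Q_p$ for $p>3$. Moreover $m$ is a square in $\Q_3$ and a sum of two squares in $\Q_2$. By the Hasse--Minkowski theorem there are $x\in\Z^3$ and an integer $t\ge1$ with $q(x)=mt^2$. Take $t$ minimal.

We apply the Davenport--Cassels descent (compare \cite[Ch. IV, Appendix]{Ser73}). Suppose $t>1$, so that $x/t\notin\Z^3$, and round the coordinates of $x/t$ to nearest integers to get $y\in\Z^3$. As $q$ is anisotropic over $\Q$, we have $0<|q(x/t-y)|\le3/4$. Let $\langle\ ,\ \rangle$ be the symmetric bilinear form with $\langle x,x\rangle=q(x)$, and set $a=q(y)-m$ and $b=2(mt-\langle x,y\rangle)$. Then
\[
q(ax+by)=m(at+b)^2,\qquad at+b=t\,q(x/t-y).
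\]
This contradicts the minimality of $t$.
\end{proof}

An element of $\Gamma^*$ with $x_0=0$ acts on $\HH$ as a half-turn. If two such elements $\sigma,\sigma'$ have coordinates $(x_1,x_2,x_3)$ and $(y_1,y_2,y_3)$, then their fixed points $p,p'$ satisfy
\begin{equation}\label{eq:cosh}
\cosh d(p,p')=\tfrac12|\operatorname{tr}\sigma\sigma'|=|x_2y_2-3x_1y_1-3x_3y_3|.
\end{equation}
Let $\sigma_1,\dots,\sigma_6$ be the half-turns with coordinates
\[
(0,1,0),\quad(0,2,1),\quad(1,4,2),\quad(2,5,2),\quad(2,4,1),\quad(1,2,0),
\]
let $p_1,\dots,p_6$ be their fixed points, and let $\Gamma\subseteq\Gamma^*$ be the group they generate. It contains $-1$. We have
\[
\sigma_1(\tau)=-1/\tau,\quad p_1=i,\qquad\sigma_2(\tau)=-\rho^2/\tau,\quad p_2=i\rho,
\]
so $M:=\sigma_2\sigma_1$ acts by $\tau\mapsto\rho^2\tau$. Put
\[
s_n:=i\rho^{2n+1/2}=M^ns_0\qquad(n\in\Z).
\]

By \eqref{eq:cosh}, $\cosh d(p_j,p_k)$ equals $2$, $4$ or $5$ according as $j-k\equiv\pm1$, $\pm2$ or $3$ modulo $6$. These are the values for the regular right-angled hexagon. Hence the $p_j$ are the consecutive corners of such a hexagon $P$, and $s_0$ is the midpoint of its side $[i,i\rho]$. The product of the reflections in the two sides through $p_j$ is $\sigma_j$. So $\Gamma/\{\pm1\}$ is the orientation-preserving subgroup of the reflection group of $P$. In particular $\Gamma$ is cocompact, and therefore has finite index in $\Gamma^*$. We call the points of the orbits $\Gamma p_j$ \emph{vertices}. They are the only points with nontrivial stabilizer in $\Gamma/\{\pm1\}$, and each such stabilizer is generated by a half-turn.

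Map $P$ conformally onto the unit disc, sending its centre to $0$ and $p_1$ to $1$. By symmetry, the corners and the midpoints of the sides go to the twelfth roots of unity. Compose with a M\"obius transformation with algebraic coefficients which takes the unit circle to $\R\cup\{\infty\}$ and the image of $p_6$ to $\infty$. Schwarz reflection extends the result to a function $J\in K$ with the following properties.
\begin{enumerate}[({J}1)]
\item $J:\HH\to\PP^1(\C)$ is onto, and its fibres are the orbits of $\Gamma$. Its local degree is $2$ at the vertices and $1$ elsewhere.
\item $J(p_6)=\infty$, and $J(p_1),\dots,J(p_5),J(s_0)$ are distinct real algebraic numbers.
\item On the imaginary axis $J$ is finite and real, and it takes the value $J(s_0)$ exactly at the points $\rho^ms_0$, $m\in\Z$.
\end{enumerate}
For (J3), note that $J$ is injective on $[i,i\rho]$, which is a fundamental domain for $\langle\sigma_1,\sigma_2\rangle$ on the axis.

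Let $Q(x):=\prod_{j=1}^5(x-J(p_j))$. Call $F\in K$ \emph{admissible} if $Q(F)$ is a square in $K$. The function $Q(J)$ has even order everywhere, so $Q(J)=W^2$ for some $W\in K$. For $\gamma\in\Gamma$ we have $W\circ\gamma=\pm W$. Since $W$ has odd order at every vertex, the sign is negative for each half-turn. In particular,
\begin{equation}\label{eq:W}
W(\rho^ms_0)=(-1)^mW(s_0)\ne0\qquad(m\in\Z).
\end{equation}

\begin{lemma}\label{lem:lift}
A function $F\in K$ is admissible if and only if $F=J\circ\phi$ for some self-map $\phi$.
\end{lemma}
\begin{proof}
The subgroup of $\Gamma/\{\pm1\}$ fixing $W$ has index two and acts freely. The quotient by it is the compact Riemann surface of $y^2=Q(x)$, and the quotient map is $(J,W)$. A solution of this equation in $K$ is a holomorphic map from $\HH$ to that surface, and it lifts to the universal covering. Conversely, $Q(J\circ\phi)=(W\circ\phi)^2$.
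\end{proof}

We call $\phi$ a \emph{lift} of $F$. It may be replaced by $\gamma\phi$ for any $\gamma\in\Gamma$. The next lemma is our interior rigidity statement.

\begin{lemma}\label{lem:stable}
Let $\phi_n$ be self-maps with $J(\phi_n(p))\to J(p)$ for $p=i$ and $p=i\rho$. Then there are $\gamma_n\in\Gamma$ such that $\gamma_n\phi_n$ tends to the identity locally uniformly. In particular, a self-map $\phi$ with $J(\phi(p))=J(p)$ for $p=i,i\rho$ is given by an element of $\Gamma$.
\end{lemma}
\begin{proof}
A vertex at distance at most $\ell$ from $i$ is fixed by a half-turn of $\Gamma$ with $0<x_2\le2$, by \eqref{eq:cosh}, and $x_2^2=1+3x_1^2+3x_3^2$. There are five such triples. They give the points $p_1$, $p_2$, $\sigma_1p_2$, $p_6$ and $\sigma_1p_6$. Only $p_2$ and $\sigma_1p_2$ lie in $\Gamma p_2$.

As $J$ is open, we can choose $\gamma_n$ with $\gamma_n\phi_n(i)\to i$. The points $\gamma_n\phi_n(p_2)$ are within $\ell+o(1)$ of $i$, and their distance to $\Gamma p_2$ tends to $0$. Replacing $\gamma_n$ by $\sigma_1\gamma_n$ when necessary, we get $\gamma_n\phi_n(p_2)\to p_2$. The maps $\gamma_n\phi_n$ form a normal family. Every limit is a self-map with two fixed points, so it is the identity.

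For the last assertion take $\phi_n=\phi$. By proper discontinuity, some $\gamma$ occurs infinitely often among the $\gamma_n$, and then $\gamma\phi$ is the identity.
\end{proof}

We also need rigidity at the boundary. Parts (ii) and (iii) below are classical in the theory of the moment problem, and are closely related to the boundary Schwarz lemma of Burns and Krantz \cite{BK94}. All asymptotic statements refer to $n\to+\infty$.

\begin{lemma}\label{lem:boundary}
Let $\psi$ be holomorphic on $\HH$ with $\Im\psi\ge0$.
\begin{enumerate}[(i)]
\item If $\psi(s_n)/s_n\to1$, then $\Im(\psi(\tau)-\tau)\ge0$ on $\HH$.
\item If $\psi(s_n)=O(|s_n|^{-2})$, then $\psi=0$.
\item If $\psi(s_n)=c-\mu/s_n+O(|s_n|^{-4})$ with $c,\mu\in\R$, then $\mu\ge0$ and $\psi=c-\mu/\tau$.
\end{enumerate}
\end{lemma}
\begin{proof}
The Herglotz representation reads
\[
\Im\psi(x+iy)=\beta y+\int_\R\frac{y\,d\nu(t)}{(x-t)^2+y^2},
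\]
where $\nu$ is a positive measure and $\beta=\lim_{y\to\infty}\Im\psi(iy)/y\geq0$. This gives (i). It also shows that $y\Im\psi(iy)$ is nondecreasing. In (ii) this quantity tends to $0$ along a sequence, so $\beta=0$ and $\nu=0$. Thus $\psi$ is constant, and the constant is $0$.

In (iii), taking imaginary parts gives $\mu\ge0$. If $\mu=0$, apply (ii) to $\psi-c$. If $\mu>0$, then $\Im\psi>0$, and $\chi=-\mu/(\psi-c)$ is a self-map with $\chi(s_n)=s_n+O(|s_n|^{-2})$. Applying (i) to $\chi$ and then (ii) to $\chi-\tau$ gives $\chi=\tau$.
\end{proof}

To use (iii) we must recover a lift from $F$, to high precision and by field operations. Lagrange interpolation does this. Put $J_k(\tau):=J(\tau+k)$ and
\[
L(F):=\sum_{j=0}^4\ j\prod_{\substack{0\le k\le4\\k\ne j}}\frac{F-J_k}{J_j-J_k}\qquad(F\in K).
\]
The proof below shows in particular that the denominators are nonzero.

\begin{lemma}\label{lem:lagrange}
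If $F(s_n)=J(s_n+w_n)$ for all large $n$, where $(w_n)$ is bounded, then $L(F)(s_n)=w_n+O(|s_n|^{-4})$.
\end{lemma}
\begin{proof}
Write $\varepsilon=\rho^{-2n}$, so that $J(s_n+w)=J(s_0+\varepsilon w)$. Let
\[
u_n(w):=\frac{J(s_0+\varepsilon w)-J(s_0)}{\varepsilon}.
\]
On bounded sets, $u_n(w)\to J'(s_0)w$ uniformly, and $J'(s_0)\ne0$. Truncating the Taylor series of the local inverse of $J$ at $s_0$ gives polynomials $P_n$ of degree at most $4$ such that $w=P_n(u_n(w))+O(\varepsilon^4)$, uniformly on bounded sets. The numbers
\[
\omega_j:=\prod_{k\ne j}\frac{u_n(w_n)-u_n(k)}{u_n(j)-u_n(k)}
\]
are bounded for large $n$. Lagrange's formula is exact for $P_n$, so
\[
L(F)(s_n)=\sum_jj\,\omega_j=\sum_jP_n(u_n(j))\,\omega_j+O(\varepsilon^4)=P_n(u_n(w_n))+O(\varepsilon^4).
\]
The right hand side is $w_n+O(\varepsilon^4)$.
\end{proof}

Combining these lemmas, we can recognize a non-compact family of functions by growth conditions along three sequences.

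\begin{proposition}\label{prop:rigid}
For $c,\mu\in\R$ and $F\in K$, the following are equivalent.
\begin{enumerate}[(i)]
\item $\mu\ge0$ and $F(\tau)=J(\tau+c-\mu/\tau)$.
\item $F$ is admissible, $F(\rho^{2n}p)=J(p)+O(\rho^{-2n})$ for each $p\in\{i,s_0,i\rho\}$, and $L(F)(s_n)=c-\mu/s_n+O(|s_n|^{-4})$.
\end{enumerate}
\end{proposition}
\begin{proof}
Assume (i). Then $\tau+c-\mu/\tau$ is a self-map, and $F(\rho^{2n}p)=J(p+O(\rho^{-2n}))$. Together with Lemma \ref{lem:lagrange}, this gives (ii).

Assume (ii), and let $\phi$ be a lift of $F$. Lemma \ref{lem:stable}, applied to the maps $\phi M^n$, gives $\gamma_n\in\Gamma$ such that $\gamma_n\phi M^n$ tends to the identity. Both $\gamma_{n+1}$ and $M^{-1}\gamma_n$ send $\phi(s_{n+1})$ to points tending to $s_0$. Since $s_0$ is not a vertex, these two transformations coincide for large $n$. Thus $M^n\gamma_n$ is eventually a fixed transformation $\gamma$. Replacing $\phi$ by $\gamma\phi$, we obtain $\phi(s_n)/s_n\to1$.

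By Lemma \ref{lem:boundary}(i), $\psi:=\phi-\tau$ has $\Im\psi\ge0$. Moreover $\rho^{-2n}\psi(s_n)\to0$, and
\[
J(s_0+\rho^{-2n}\psi(s_n))=F(s_n)=J(s_0)+O(\rho^{-2n}).
\]
As $J'(s_0)\ne0$, the sequence $\psi(s_n)$ is bounded. Lemma \ref{lem:lagrange} now gives $\psi(s_n)=c-\mu/s_n+O(|s_n|^{-4})$, and (i) follows from Lemma \ref{lem:boundary}(iii).
\end{proof}

\section{Diophantine families}

Our aim in this section is to express condition (ii) of Proposition \ref{prop:rigid} by equations. Call a subset of $K^r$ \emph{diophantine} if it is defined by an existential $\lr$-formula with parameters in $\overline\Q(\tau)$. An equality $f(p)=h(p)$ will include the requirement that both functions be holomorphic at $p$. We use two principles throughout.
\begin{enumerate}[({D}1)]
\item If $p\in\HH$ is algebraic, then the relation $f(p)=h(p)$ is diophantine. Indeed, by Theorem \ref{thm:siegel} it says that $f$ and $(f-h)/(\tau-p)$ lie in $T_{\tau-p}$.
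\item Let $\alpha$ be an automorphism of $\HH$ with algebraic coefficients. The field automorphism $f\mapsto f\circ\alpha$ preserves $\overline\Q(\tau)$, so it takes diophantine sets to diophantine sets.
\end{enumerate}

\begin{lemma}\label{lem:J}
The singletons $\{J\}$, $\{W\}$ and $\{J\circ\alpha\}$, with $\alpha$ as in {\rm(D2)}, are diophantine.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:stable}, $J$ is the only admissible function which takes the algebraic values $J(i)$ at $i$ and $J(i\rho)$ at $i\rho$. The square root $W$ of $Q(J)$ is determined by its algebraic value at $s_0$. Now use (D1) and (D2).
\end{proof}

These functions may therefore be used as parameters. In particular, the graph of $L$ is diophantine. For the rest of the section put
\[
g:=J-J(s_0),\qquad Z:=\Gamma s_0,\qquad A:=\{s_n:n\in\Z\}\subseteq Z.
\]
The zeros of $g$ are simple and form the set $Z$, and its poles are double. So $R_Z=T_g$ is diophantine. This is where we need Theorem \ref{thm:siegel} for an infinite set of points.

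\begin{lemma}\label{lem:RA}
The ring $R_A$ is diophantine. Hence so is its ideal $gR_A$ of functions vanishing on $A$.
\end{lemma}
\begin{proof}
The entries of $\Gamma$, the vertices and the points of $Z$ all lie in $k=\Q(i,\sqrt\rho)$. The degree of $k$ is a power of $2$, so $\vartheta=\sqrt[3]2$ has degree $3$ over $k$. Let
\[
h_1:=W-W(s_0),\qquad h_2:=J(\vartheta\tau)-J\big(\tau/(\rho\vartheta)\big).
\]
The poles of $J$ and $W$ are vertices, and $\vartheta\notin k$. Hence $h_1,h_2\in R_Z$.

We claim that the common zeros of $h_1$ and $h_2$ in $Z$ are the points of $A$. Both vanish on $A$, by \eqref{eq:W} and because $\sigma_1(\vartheta s_0)=s_0/(\rho\vartheta)$. Conversely, let $s\in Z$ and $h_2(s)=0$. Then some $\left(\begin{smallmatrix}a&b\\c&e\end{smallmatrix}\right)\in\Gamma$ sends $s/(\rho\vartheta)$ to $\vartheta s$, that is,
\[
e\rho s\,\vartheta^2+(cs^2-b\rho)\,\vartheta-as=0.
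\]
The three coefficients lie in $k$, so they vanish. Thus $a=e=0$, $bc=-1$ and $s^2=-b^2\rho$. So $s$ is on the imaginary axis, and $s=\rho^ms_0$ by (J3). If also $h_1(s)=0$, then $m$ is even by \eqref{eq:W}. This proves the claim.

By interpolation on $Z$, the diophantine set $I=gR_Z+h_1R_Z+h_2R_Z$ consists exactly of the elements of $R_Z$ vanishing on $A$. Finally, $f\in R_A$ if and only if $uf\in R_Z$ for some $u\in1+I$. For the forward direction, take $u$ holomorphic, equal to $1$ on $A$, and with zeros of sufficiently high order on $Z\setminus A$.
\end{proof}

Next we need to compare the values of a function at different points of $A$. The functions $J(\theta\tau)$ with $\theta>0$ are constant on $A$. We single them out by the fact that a closed geodesic is the shortest loop in its free homotopy class.

\begin{lemma}\label{lem:slide}
There is a diophantine set $\mathcal{G}\subseteq\{J(\theta\tau):\theta>0\}$ which contains $J(\theta\tau)$ for all $\theta$ close to $1$.
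\end{lemma}
\begin{proof}
For rational $\eta>0$, let $\U_\eta$ be the set of admissible $F$ with the following property: for each $p\in\{i,i\rho\}$ there is an admissible $H$ such that $H(p+\eta)=J(p)$ and $H(p)=F(p)$. This set is diophantine. Two points can be sent by a self-map to any two points which are no farther apart. Hence $\U_\eta$ contains $J(\theta\tau)$ for $\theta$ close to $1$.

On the other hand, if $F\in\U_\eta$, then $F(p)$ lies in the image under $J$ of the closed ball of radius $d(p,p+\eta)$ about $p$. So Lemma \ref{lem:stable} applies to lifts of any sequence $F_n\in\U_{\eta_n}$ with $\eta_n\to0$. Choose $\delta>0$ such that $J$ is injective on each of the balls of radius $\delta$ about $s_0$ and $\rho s_0$. We can then fix $\eta$ so that every member of $\U_\eta$ has a lift which moves each of $s_0/\rho$, $s_0$ and $\rho s_0$ by less than $\delta$.

Let $\mathcal{G}$ be the set of $F\in\U_\eta$ for which there is $G\in\U_\eta$ with
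\begin{equation}\label{eq:slide}
F(s_0)=G(s_0),\qquad F(\rho s_0)=G(s_0/\rho).
\end{equation}
These equalities say that $F$ agrees with $G(-\rho/\tau)$ at $s_0$ and at $\rho s_0$. The functions $G(-\rho/\tau)$ with $G\in\U_\eta$ form a diophantine set by (D2). So $\mathcal{G}$ is diophantine by (D1). Taking $G=F$ shows that it contains $J(\theta\tau)$ for $\theta$ close to $1$.

Now let $F,G\in\U_\eta$ satisfy \eqref{eq:slide}, and let $\phi,\chi$ be lifts of $F,G$ as above. Put $w=\chi(s_0/\rho)$. By the choice of $\delta$, we have $\phi(s_0)=\chi(s_0)$ and $\phi(\rho s_0)=\rho^2w$. The Schwarz--Pick lemma gives
\[
d(w,\phi(s_0))\le\ell,\qquad d(\phi(s_0),\rho^2w)\le\ell.
\]
But $d(w,\rho^2w)\ge2\ell$, with equality only if $w$ is on the imaginary axis. So $w$ is on the axis, and $\phi(s_0)$ is the midpoint $\rho w$. With $\theta=\rho w/s_0>0$, the map $\phi$ agrees with $\tau\mapsto\theta\tau$ at $s_0$ and $\rho s_0$. Hence $F=J(\theta\tau)$.
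\end{proof}

Let $\RR$ be the set of $f\in R_A$ whose restriction to $A$ is a real constant.

\begin{lemma}\label{lem:R}
The set $\RR$ is diophantine.
\end{lemma}
\begin{proof}
If $F=J(\theta\tau)\in\mathcal{G}$, then $F-J$ takes on $A$ the constant real value $J(\theta s_0)-J(s_0)$. These values fill a neighbourhood of $0$ in $\R$, so every real number is a quotient of two of them. Therefore $f\in\RR$ if and only if there are $F_1,F_2\in\mathcal{G}$ such that $F_1-J$ is a unit of $R_A$ and $f-(F_2-J)/(F_1-J)\in gR_A$.
\end{proof}

Let $\B$ be the set of $f\in K$ such that $f(s_n)$ is finite for all large $n$ and $f(s_n)=O(1)$.

\begin{lemma}\label{lem:B}
The set $\B$ is diophantine.
\end{lemma}
\begin{proof}
We first treat the set $\B_0$ of those $f\in R_A$ which are bounded on all of $A$. We claim that $f\in\B_0$ if and only if there are $c\in\RR$ and an admissible $H$ such that
\begin{equation}\label{eq:bounded}
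h:=\frac{H-J(s_0)}{g}\in R_A\qquad\text{and}\qquad f-ch\in gR_A.
\end{equation}
Suppose \eqref{eq:bounded} holds, and let $s\in A$. Then $H(s)=J(s)$, so $H$ has a lift $\phi$ fixing $s$. Hence $|h(s)|=|H'(s)/J'(s)|=|\phi'(s)|\le1$, and $f\in\B_0$.

Conversely, let $f\in\B_0$. The coordinate $\zeta=\log(\tau/s_0)/(2\ell)$ maps $\HH$ onto a horizontal strip of finite width, and sends $s_n$ to $n$. In this coordinate $J$ has period $1$, so $dJ/d\zeta$ has the same value $\kappa\ne0$ at all integers. For a real constant $c>0$, put
\[
H:=J(s_0)+\frac{\kappa}{c}\sum_{n\in\Z}f(s_n)\,\frac{\sin^3\pi(\zeta-n)}{\pi^3(\zeta-n)^2}.
\]
On the strip, the $n$-th term is at most a fixed multiple of $(1+|\Re\zeta-n|)^{-2}$ in modulus. So the series defines a bounded holomorphic function. At each integer $n$ it vanishes and has derivative $f(s_n)$, which gives \eqref{eq:bounded}. For large $c$, the function $Q(H)$ has neither zeros nor poles, so $H$ is admissible. This proves the claim.

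Now $f\in\B$ if and only if there is $u\in K$ with $\tau(u-1)\in\B_0$ and $uf\in\B_0$. Indeed, such a $u$ satisfies $u(s_n)\to1$, which forces $f\in\B$. Conversely, suppose that $f(s_n)$ is finite and bounded for $n>n_0$. Take $u$ holomorphic and equal to $1$ at these points, such that both $u$ and $uf$ vanish at $s_n$ for $n\le n_0$.
\end{proof}

\begin{proposition}\label{prop:family}
The set of triples $(f_1,f_2,F)\in\RR^2\times K$ such that
\[
f_2(s_0)\ge0\qquad\text{and}\qquad F(\tau)=J\big(\tau+f_1(s_0)-f_2(s_0)/\tau\big)
\]
is diophantine.
\end{proposition}
\begin{proof}
For $p\in\{i,s_0,i\rho\}$, let $\B_p$ be the set of $f\in K$ with $f(\rho^{2n}p)=O(1)$. It is diophantine by Lemma \ref{lem:B} and (D2). By Proposition \ref{prop:rigid}, the triples in question are those for which $F$ is admissible, $\tau(F-J)$ lies in all three sets $\B_p$, and
\[
\tau^4\big(L(F)-f_1+f_2/\tau\big)\in\B.\qedhere
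\]
\end{proof}

\section{The unit disc}

Say that $D\subseteq\R^r$ is \emph{representable} if the set
\[
\{(f_1,\dots,f_r)\in\RR^r:(f_1(s_0),\dots,f_r(s_0))\in D\}
\]
is diophantine. Evaluation at $s_0$ is a ring homomorphism from $\RR$ onto $\R$. So by (D1) and Lemma \ref{lem:R}, the zero set of a polynomial with real algebraic coefficients is representable. Representable sets are closed under finite unions, finite intersections, cartesian products and coordinate projections.

\begin{proposition}\label{prop:Z}
The set $\Z\subseteq\R$ is representable.
\end{proposition}
\begin{proof}
At $\tau=i$, the function $J(\tau+c-\mu/\tau)$ takes the value $J(c+i(1+\mu))$. Proposition \ref{prop:family} and (D1) therefore show that
\[
\{(x,y)\in\R^2:y\ge1,\ J(x+iy)=a\}
\]
is representable for every algebraic number $a$. For $\gamma\in\SL_2(\R)$ and algebraic $p\in\HH$, the real and imaginary parts of $\gamma p$ are rational functions of the entries of $\gamma$, with real algebraic coefficients. Hence
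\[
\Gamma':=\{\gamma\in\SL_2(\R):\Im\gamma p\ge1\text{ and }J(\gamma p)=J(p)\text{ for }p=i,i\rho\}
\]
is a representable subset of $\R^4$.

By Lemma \ref{lem:stable}, $\Gamma'\subseteq\Gamma$. If $\gamma\in\Gamma$, then $M^n$ and $M^n\gamma$ lie in $\Gamma'$ for large $n$. So $\Gamma=\{\gamma_1^{-1}\gamma_2:\gamma_1,\gamma_2\in\Gamma'\}$ is representable. So is $\Gamma^*$, which is a finite union of cosets of $\Gamma$ by matrices with algebraic entries. The set $D$ of coordinates $x_3$ of the matrices \eqref{eq:matrix} is then representable. Lemma \ref{lem:even} gives $2\Z\subseteq D\subseteq\Z$, and so $\Z=D\cup(D+1)$.
\end{proof}

It only remains to return to the disc and to remove the algebraic coefficients.

\begin{thm}\label{thm:disc}
The set
\[
\mathcal{Z}:=\{f\in\M(\D): f\text{ is holomorphic at }0\text{ and }f(0)\in\Z\}
\]
is existentially definable in $\M(\D)$ with $z$ as the only parameter. Hilbert's tenth problem with coefficients in $\Z[z]$ is unsolvable for $\M(\D)$ and for $\O(\D)$.
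\end{thm}
\begin{proof}
By Proposition \ref{prop:Z} and (D1), the set of $f\in K$ with $f(s_0)\in\Z$ is diophantine. By (D2), the same is true with $i$ in place of $s_0$. Identify $K$ with $\M(\D)$ through $\tau=i(1+z)/(1-z)$. We obtain an existential definition of $\mathcal{Z}$ whose parameters are $z$ and finitely many algebraic numbers. These numbers lie in $\Q(i,\xi)$ for some real algebraic $\xi$. So $\mathcal{Z}$ is defined by $\Phi(f;z,\xi,i)$ for an existential $\lr$-formula $\Phi$.

The automorphism $f(z)\mapsto\overline{f(\bar z)}$ fixes $z$ and $\xi$, sends $i$ to $-i$, and preserves $\mathcal{Z}$. Hence $i$ may be replaced by an existentially quantified root of $x^2+1$. To remove $\xi$, choose rationals $r$ and $\varepsilon>0$ such that $\xi$ is the only root $a\in\C$ of its minimal polynomial with $|a-r|\le\varepsilon$. For a constant $a$, this inequality says that $(a-r)z-\varepsilon$ has no zero in $\D$, or equivalently that it is a square in $\M(\D)$. So $\xi$ is existentially definable from $z$. This proves the first assertion.

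A polynomial $P\in\Z[x_1,\dots,x_n]$ has a zero in $\Z^n$ if and only if there are $f_1,\dots,f_n\in\mathcal{Z}$ with $P(f_1,\dots,f_n)\in zT_z$. This existential sentence can be effectively rewritten as a single equation over $\Z[z]$. Indeed, inequations are removed by introducing inverses, disjunctions by taking products, and $a=b=0$ is equivalent to $a^2-zb^2=0$. Matiyasevich's theorem \cite{Mat70} now gives the result for $\M(\D)$.

For $\O(\D)$, write each meromorphic unknown as a quotient of holomorphic ones and clear denominators. We only have to express $b\ne0$ by an equation in $\O(\D)$, which is done by a standard device:
\[
b\ne0\iff\exists u,v,w\ \ bw=(1+zu)\big(1+(2z-1)v\big).
\]
The two factors on the right take the value $1$ at $0$ and at $1/2$ respectively, so their product is nonzero. Conversely, if $b=z^mb_1$ with $b_1(0)\ne0$, choose $u$ and $v$ so that the factors are $b_1/b_1(0)$ and $(2z)^m$.
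\end{proof}

\end{document}
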